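\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}
\title{Condensation and Universality in a Class of\\ Spatial Fragmentation-Coalescence Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study clusters that perform random walks on a lattice, coalesce on contact and shed fragments of bounded size. The class contains the aggregation-chipping model of Majumdar, Krishnamurthy and Barma, whose stationary distribution has no known formula. In every dimension we prove that there is a critical density, above which the excess mass forms a single cluster and the rest of the system is exactly critical. For $d\geq2$ the critical cluster size obeys a power-law lower bound. In sufficiently high dimension we show that its tail is asymptotic to a multiple of $k^{-3/2}$, whatever the jump law and fragmentation rates, and we identify the universal near-critical scaling function.
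\end{abstract}

\section{Introduction}
When clusters both merge and break apart, the competition can leave a system with no characteristic cluster size. Most of what is known about this effect concerns well-mixed systems, in which each cluster interacts equally with every other. For one such class, Kyprianou, Pagett and Rogers \cite{KPR} settled two basic questions. The cluster size distribution is self-averaging, so that rate equations describe large systems. It is also universal: as fragmentation becomes rare, it approaches a power law whose exponent does not depend on the coalescence rates.

Physical clusters have positions and meet only their neighbours. A fragment lands beside its parent and may be recaptured, so nearby sizes are correlated and no law of large numbers delivers the rate equations. Both questions then become much harder. The standard test case is the aggregation-chipping model of Majumdar, Krishnamurthy and Barma \cite{MKB1,MKB2}. They predicted that at any sufficiently large density one giant cluster forms, and that the remaining clusters follow a power law without any tuning of parameters. They asked above which dimension the mean-field exponent is exact. Rajesh and Majumdar \cite{RM} conjectured that it is exact in all dimensions.

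We prove self-averaging and the predicted phase diagram in every dimension, for a class of processes containing this model. We also prove that the self-organised state is heavy-tailed for $d\geq2$, and that it has exactly the mean-field exponent when the dimension is large.

\subsection{Spatial Fragmentation-Coalescence Processes}
Let $p$ be a symmetric probability distribution on $\Z^d\setminus\{0\}$ whose support generates $\Z^d$. Fix rates $\lambda_1,\dots,\lambda_J\geq0$ with $\lambda_J>0$. Each site $x$ holds a cluster of $m_x\geq0$ particles, and there are two kinds of move.
\begin{enumerate}
\item At rate $p(y-x)$ the cluster at $x$ jumps to $y$ and merges with whatever is there.
\item For each $j\leq J$, at rate $\lambda_jp(y-x)$ a fragment of $m_x\wedge j$ particles does the same.
\end{enumerate}
The chipping model is the case of nearest-neighbour jumps with $J=1$ and $\lambda_1=w$. In general we put $\lambda_\infty=1$ and
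\[
\Lambda=1+\sum_{j\leq J}\lambda_j,\qquad w=\sum_{j\leq J}j\lambda_j,\qquad
v(k)=\sum_{j\leq J}\lambda_j(k\wedge j),\qquad v_2(k)=\sum_{j\leq J}j\lambda_j(k\wedge j).
\]
We build the process from independent Poisson \emph{arrows}. For $j\in\{1,\dots,J,\infty\}$, arrows of type $j$ from $x$ to $y$ occur at rate $\lambda_jp(y-x)$ and carry a \emph{load} of $m_x\wedge j$ particles. An unrestricted sum over $j$ includes $j=\infty$. Each site is touched by arrows at rate $2\Lambda$. Its state at a given time therefore depends on only finitely many arrows and initial values, and the process is well defined.

The finite system has $N$ particles on the torus $(\Z/L\Z)^d$, with $n=L^d$ sites and displacements read modulo $L$. It has a unique stationary law $\pi_{n,N}$, because all the particles can always be gathered at the origin. On $\Z^d$, an \emph{equilibrium of density $\rho<\infty$} is a translation-invariant stationary law under which the spatial average of $m$ is almost surely $\rho$.

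We write $p_t$ for the law at time $t$ of the rate-one random walk with steps $p$. The letters $c,C$ denote positive constants that depend only on $p$ and the $\lambda_j$.

\subsection{Main Results}
The first result describes the thermodynamic limit. It holds for all $d\geq1$.

\begin{theorem}\label{thm1}
There is a critical density $\rho_c\in(0,\infty)$ such that an equilibrium $\nu_\rho$ of density $\rho$ exists if and only if $\rho\leq\rho_c$. It is unique and spatially ergodic. If $n\to\infty$ and $N/n\to\rho\in[0,\infty)$, then $\pi_{n,N}$ converges locally to $\nu_{\rho\wedge\rho_c}$, and under $\pi_{n,N}$
\[
\frac1n\#\{x:m_x=k\}\to\nu_{\rho\wedge\rho_c}(m_0=k),\qquad \frac1n\max_xm_x\to(\rho-\rho_c)_+
\]
in $L^2$, for each $k$. If $J=1$ then, whatever $d$ and $p$,
\[
\rho_c=\sqrt{1+w}-1,\qquad \nu_\rho(m_0>0)=\frac{\rho(w-\rho)}{w(1+\rho)}.
\]
\end{theorem}

Thus all densities $\rho\geq\rho_c$ lead to the same state $\nu_{\rho_c}$ outside the largest cluster. The second result shows that this state is heavy-tailed.

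\begin{theorem}\label{thm2}
If $p$ is transient, and in particular if $d\geq3$, then
\[
\E_{\nu_{\rho_c}}(m_0-k)_+\geq ck^{-2},\qquad k\geq2.
\]
If $d=2$, the same holds with $ck^{-2}(\log k)^{-8}$ on the right.
\end{theorem}

The third result identifies the power law and the way in which it is approached.

\begin{theorem}\label{thm3}
There is an absolute constant $d_0$ with the following property. Suppose that
\begin{equation}\label{hyp}
p_t(0)\leq Ct^{-d_0/2},\qquad t\geq1.
\end{equation}
Then there exists $b\in(0,\infty)$ such that
\[
\nu_\rho(m_0>k)=(1+o(1))\sqrt{\frac{b}{4\pi}}\;k^{-3/2}\exp\Big(-\frac{(\rho_c-\rho)^2k}{b}\Big)
\]
as $k\to\infty$ with $\rho\leq\rho_c$ and $(\rho_c-\rho)^2k$ bounded, in particular for $\rho=\rho_c$. Moreover, $\E_{\nu_\rho}m_0^2$ is finite for every $\rho<\rho_c$, and $(\rho_c-\rho)\E_{\nu_\rho}m_0^2\to b$ as $\rho\uparrow\rho_c$.
\end{theorem}

Condition \eqref{hyp} holds for every $p$ when $d\geq d_0$. It also holds in any dimension when $p(x)\asymp|x|^{-d-\alpha}$ with $\alpha>0$ small enough. The geometry and the rates enter the conclusion only through the two numbers $\rho_c$ and $b$. The tail $k^{-3/2}$ is the summed form of the law $P(k)\approx k^{-5/2}$ predicted in \cite{MKB1,RM}.

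\begin{remark}
Our proof gives $d_0=10^5$, a value we have not tried to reduce. For short-range jumps in dimension below $d_0$, the conjecture of \cite{RM} on the exponent remains open. We also do not obtain asymptotics for the individual probabilities $\nu_{\rho_c}(m_0=k)$.
\end{remark}

The reason for the exponent is as follows. Let $A(\theta)$ be the mass density held, roughly speaking, in clusters larger than $1/\theta$. If sites were independent, stationarity would give $A^2+\delta A\approx b\theta$, where $\delta$ is the net rate at which a very large cluster loses mass. At the critical density $\delta=0$, which leaves $A\approx\sqrt{b\theta}$. On the lattice, a random walk identity shows that the left side survives unchanged, and we show that the correlations alter only $b$. They are not small, however, and could conceivably cancel $b$ altogether. We exclude this by running two densities on the same arrows, which reveals a positivity that cannot be seen in the formula for either one.

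\subsection{Related work}
The rate equations for chipping were solved in \cite{KR,MKB1,MKB2}. On the lattice, the closest work is that of Rajesh and Majumdar \cite{RM}, who discovered identity \eqref{RMid} below for the chipping model. They derived the value $\sqrt{1+w}-1$ from it, assuming that the second moment stays bounded below that density and that the occupation probability saturates above it. Together with monotonicity, their identity already forces macroscopic clusters above this value. Theorem \ref{thm1} shows, without those assumptions, that none appear earlier and that exactly one appears afterwards. It also identifies the limiting state. The evidence for the lattice exponent in \cite{RM} is numerical.

Rigorous work on condensation has largely relied on stationary measures of product form, as for zero-range processes \cite{GSS}; see \cite{BCGJ} for recent results. In those models the power law is built into the rates. Rafferty, Chleboun and Grosskinsky \cite{RCG} showed, under a regularity assumption, that homogeneous systems with product measures which condense at finite density cannot be monotone. They noted that the monotone examples without product measures had been treated only heuristically. Our processes are monotone.

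Connaughton, Rajesh, Tribe and Zaboronski \cite{CRTZ} studied the phase transition of a related lattice model in which evaporation and deposition replace chipping, so that mass is not conserved. On the complete graph, self-organised criticality with the same exponent as ours was proved for forest fires by R\'ath and T\'oth \cite{RT}.

Several of our tools are borrowed. The uniqueness argument follows Liggett \cite{Lig} and Andjel \cite{And}, combined with the Yamada--Watanabe device of conditionally independent copies. Theorem \ref{thm2} bounds fluctuations from below by a small change of measure, in the manner of Chatterjee \cite{Cha}. Tracing coalescing walks backwards to decouple nearby sites is an idea from \cite{Arr,BK}.

\section{Thermodynamic limit}
We will often label the particles and let an arrow of type $j$ carry the $j$ lowest labels at its starting site. The particles below any given label then evolve as if the others were absent. For particles $i\neq k$ at positions $Y_i,Y_k$, let $\kappa_{ik}$ be the total rate of arrows that would carry exactly one of them. The direction of an arrow has no bearing on its load, and $p$ is symmetric. Hence
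\begin{equation}\label{walk}
Y_i-Y_k\text{ makes steps of law $p$ at rate }\kappa_{ik},\qquad 2\cdot\ind\{Y_i\neq Y_k\}\leq\kappa_{ik}\leq2\Lambda.
\end{equation}
Generating functions will be written in terms of
\[
g(k)=g_\theta(k)=\frac{1-(1-\theta)^k}{\theta}=\sum_{i=0}^{k-1}(1-\theta)^i,\qquad 0<\theta\leq\tfrac12.
\]
We have $g(k+l)=g(k)+g(l)-\theta g(k)g(l)$, and the increment $g(k+l)-g(k)$ increases to $l$ as $\theta\downarrow0$.

\subsection{Two-Point Calculation}
To a translation-invariant law $\mu$ we attach the quadratic polynomial
\[
Q_\mu(r)=r^2-wr+\E_\mu\big[r\,v(m_0)+v_2(m_0)\big].
\]
For $r\geq0$ it is increasing in $\mu$ for the stochastic order. The next two lemmas give it opposite signs in finite and in infinite volume. Both use the relation $\sum_j\lambda_j(k\wedge j)(k-k\wedge j)=wk-v_2(k)$.

\begin{lemma}\label{lem:torus}
In the stationary labelled system on the torus, for all $i\neq k$ and all $z$,
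\begin{equation}\label{flat}
\E[\kappa_{ik};\,Y_i-Y_k=z]=\E[\kappa_{ik}]/n.
\end{equation}
Consequently
\begin{equation}\label{RMid}
Q_{\pi_{n,N}}(N/n)=\E\sum_x(m_x/n)^2+O(1/n).
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{walk} and stationarity, the left side of \eqref{flat} is a $p$-harmonic function of $z$. It is therefore constant. Now take $z=0$ and sum over ordered pairs. Since $\sum_{i\neq k}\kappa_{ik}=2\sum_x\sum_j\lambda_j(m_x\wedge j)(N-m_x\wedge j)$, we get
\[
2n\,\E[wm_0-v_2(m_0)]=2N\,\E[m_0+v(m_0)]-2\E m_0^2+O(1),
\]
which is \eqref{RMid}.
\end{proof}

\begin{lemma}\label{lem:Q}
If $\mu$ is an equilibrium of density $r$, then $Q_\mu(r)\leq0$. In particular $r\leq w$.
\end{lemma}
\begin{proof}
Put $u_x=m_x+v(m_x)$, and define
\[
h(0)=\E[wm_0-v_2(m_0)]<\infty,\qquad h(z)=\tfrac12\E[u_0m_z+m_0u_z]\in[0,\infty],\quad z\neq0.
\]
We claim that $h=p*h$. An arrow carrying $k$ particles from $0$ to $z$ changes $g(m_0)+g(m_z)$ by $\theta g(k)(g(m_0-k)-g(m_z))$. By stationarity and translation invariance, this has mean zero when summed against the rates. Divide by $\theta$ and let $\theta\downarrow0$. Monotone convergence gives the claim at $0$.

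For $z\neq0$ consider $g(m_0)g(m_z)$, and regard each arrow as first removing its load and then depositing it. The mean rate of loss by removal equals the mean rate of gain by deposit. As $\theta\downarrow0$, the loss increases to $2h(z)$. The gain from arrows joining $0$ and $z$ increases to $2p(z)h(0)$, and the gain from all other arrows increases to $2\sum_{y\neq z}p(y)h(z-y)$. This proves the claim.

It follows that $h(0)=\sum_zp_t(z)h(z)\geq\E[u_0\sum_{z\neq0}p_t(z)m_z]$. The inner sum tends to $r$ in $L^1$ by the mean ergodic theorem. Fatou's lemma gives $h(0)\geq r\E u_0$, as required.
\end{proof}

\subsection{Self-averaging}
\begin{lemma}\label{lem:unique}
There is at most one equilibrium $\nu_r$ of density $r$. If it exists, its stationary version $m^r(s)$, $s\in\mathbb{R}$, is a translation-equivariant function of the arrows up to time $s$. In particular $\nu_r$ is spatially ergodic. Moreover $m^r\leq m^{r'}$ whenever $r\leq r'$.
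\end{lemma}
\begin{proof}
Take equilibria of densities $r\leq r'$. Extend each to a two-sided stationary process jointly with its arrows, and make the two processes $m,m'$ conditionally independent given the arrows. The conditional law of either state at time $s$ depends only on the arrows up to time $s$. The pair is thus independent of later arrows, and it is a stationary, translation-invariant solution of the coupled dynamics.

Let $\Delta=m'-m$. Load and remainder are both non-decreasing functions of cluster size, so an arrow from $x$ to $y$ never increases $|\Delta_x|+|\Delta_y|$. An arrow of type $\infty$ decreases it strictly if $\Delta_x\Delta_y<0$. Since $\E|\Delta_0|$ is finite and constant in time, $\P(\Delta_x\Delta_y<0)=0$ whenever $p(y-x)>0$.

The same holds for all $x,y$. Otherwise, take a shortest path with steps in the support of $p$ whose ends have opposite signs with positive probability. By minimality, $\Delta$ vanishes on its interior almost surely on that event. With positive probability, the only arrow touching the path in the next unit of time is one of type $\infty$ along its first step. This produces a shorter such path, a contradiction.

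Hence $\Delta$ almost surely has a single sign. Its spatial average is $r'-r$, so $\Delta\geq0$, and $\Delta=0$ if $r=r'$. Finally, two conditionally independent copies can coincide only if they are functions of the arrows.
\end{proof}

We write $Q_r=Q_{\nu_r}$ and $V(r)=\E v(m^r_0)$. The function $V$ is non-decreasing.

\begin{proof}[Proof of Theorem \ref{thm1}]
Labels couple the systems with $N\leq N'$ particles monotonically, with mean difference $(N'-N)/n$ at each site. Hence any sequence of tori has a subsequence along which, for every $\rho$, the laws $\pi_{n,N}$ with $N/n\to\rho$ have a local limit $\mu_\rho$. These limits are translation invariant and stationary. They are increasing and weakly continuous in $\rho$.

Under $\mu_\rho$ the spatial average $R$ of $m$ exists, and $\E R\leq\rho$ by Fatou's lemma. The dynamics conserves $R$, since the mean mass crossing the boundary of a large box in bounded time is negligible compared with its volume. Conditioning on $R$ thus represents $\mu_\rho$ as a mixture of the equilibria $\nu_R$. By Lemmas \ref{lem:torus} and \ref{lem:Q},
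\begin{align*}
0\leq\E Q_R(\rho)&\leq\E[Q_R(\rho)-Q_R(R)]=\E\big[(\rho-R)(\rho+R+V(R)-w)\big]\\
&\leq(\rho-\E R)\big(\rho+\E R+\E_{\mu_\rho}v(m_0)-w\big)-\Var R,
\end{align*}
where the last step uses $\operatorname{Cov}(R,V(R))\geq0$.

Let $\rho_c$ be the unique solution of $2\rho+\E_{\mu_\rho}v(m_0)=w$. For $\rho<\rho_c$ the second bracket in the last line is negative. This forces $R=\rho$ almost surely, so $\mu_\rho=\nu_\rho$ and $Q_\rho(\rho)=0$. By continuity $Q_{\mu_{\rho_c}}$ vanishes at $\rho_c$, and by the choice of $\rho_c$ so does its derivative. Thus
\begin{equation}\label{square}
Q_{\mu_{\rho_c}}(r)=(r-\rho_c)^2.
\end{equation}
An equilibrium of density $r>\rho_c$ would dominate every $\nu_\rho$ with $\rho<\rho_c$. It would then satisfy $Q_r(r)\geq(r-\rho_c)^2>0$, contrary to Lemma \ref{lem:Q}. For $\rho\geq\rho_c$, monotonicity gives $R\geq\rho_c$ almost surely, and therefore $\mu_\rho=\nu_{\rho_c}$. So $\rho_c$ is the largest density of an equilibrium. It does not depend on the subsequence, and local convergence follows.

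The limit is ergodic, so torus averages of bounded single-site functions converge in $L^2$ to their means. Put $e=(\rho-\rho_c)_+$ and $m^*=\max_xm_x/n$. Averaging $m_x\ind\{m_x\leq K\}$ with $K$ large shows that $m^*\leq e+o(1)$ and $\sum_x(m_x/n)^2\leq em^*+o(1)$ in probability. By \eqref{RMid}, the mean of the last sum tends to $Q_{\rho\wedge\rho_c}(\rho)=e^2$. These variables are bounded, so $m^*\to e$ in $L^2$.

If $J=1$ then $v(k)=v_2(k)=w\ind\{k>0\}$. The occupation probability follows from $Q_\rho(\rho)=0$, and comparing coefficients in \eqref{square} gives $\rho_c^2+2\rho_c=w$.
\end{proof}

We now compare a density $\rho\leq\rho_c$ with the critical one. Write
\[
\eps=\rho_c-\rho,\quad m=m^\rho,\quad M=m^{\rho_c},\quad D=M-m,\quad \tau_j=M_0\wedge j-m_0\wedge j,\quad \tau=\tau_J.
\]
We rank the particles of $D$ above those of $m$. Then $\tau_j\leq\tau$ is the number of particles of $D$ that an arrow of type $j\leq J$ would carry from the origin. By \eqref{square} and $Q_\rho(\rho)=0$,
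\begin{equation}\label{tau}
\sum_{j\leq J}\lambda_j(\rho+j)\E\tau_j=\eps^2,\qquad V(\rho)+\sum_{j\leq J}\lambda_j\E\tau_j=w-2\rho_c.
\end{equation}
In particular
\begin{equation}\label{delta}
Q_\rho(\rho-A)=A^2+\delta A,\qquad\text{where}\quad\delta=w-2\rho-V(\rho)\in[2\eps,\,2\eps+C\eps^2].
\end{equation}

\begin{corollary}\label{cor:pair}
For $y\neq0$ and $0\leq\rho'\leq\rho_c$,
\[
\E\big[D_0(M_y-m^{\rho'}_y)\big]\leq C\eps(\rho_c-\rho'),\qquad \E[\tau D_0]\leq C\eps^2.
\]
\end{corollary}
\begin{proof}
By Lemma \ref{lem:unique}, the torus systems formed by the labels up to $\rho'n$, $\rho n$ and $\rho_cn$ converge jointly to $(m^{\rho'},m,M)$. Sum \eqref{flat} over the relevant pairs of labels, and use \eqref{walk} and Fatou's lemma. With $z=y$ this gives the first bound. With $z=0$ it gives $\lambda_J\E[\tau(D_0-\tau)]\leq C\eps^2$. Finally, $\E\tau^2\leq J\E\tau\leq C\eps^2$ by \eqref{tau}.
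\end{proof}

\subsection{Heavy tails}
By \eqref{tau}, a particle with a nearly critical label is rarely in a position to be chipped off. We show that this is possible only if its cluster is often large.

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\gamma$ be the probability that a walk with steps $p$ and rate $2\Lambda$, started at a point of law $p$, avoids the origin up to time $t$. In the transient case $\gamma\geq c$. If $d=2$ then $\gamma\geq c/\log t$, by the last-exit decomposition and the bound $p_s(0)\leq C/s$. Take $t$ large, an integer $k\leq c_1\gamma\sqrt t$, and $\eps=c_2\gamma^4/t$, where $c_1,c_2$ are small constants.

Consider a large stationary torus with $N=\lfloor\rho_cn\rfloor$. Let $h_i$ be the number of lower labels at the site of particle $i$. The sum of $\P(h_i<J)$ over the $\lfloor\eps n\rfloor$ highest labels is $n(\E\tau+o(1))\leq C\eps^2n$. So at least half of these labels satisfy $\P(h_i<J)\leq C\eps$. Fix one of them and discard all higher labels. The set $\{h_i<J\}$ is entered as often as it is left, and it is left at rate at most $2\Lambda$. It is therefore visited during $[0,t]$ with probability at most $Ct\eps$.

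Now replace the cluster of $i$ by an infinite reservoir. Let $S$ be the initial value of $h_i$, plus the mass absorbed by the reservoir, minus the mass it emits, up to time $t$. Unless the original process visits $\{h_i<J\}$, we have $S=h_i(t)$. Hence
\[
\P(S<0)\leq Ct\eps,\qquad\P(S\geq k)\leq\P(h_i\geq k)+Ct\eps.
\]

Add further arrows of type $J$ leaving the reservoir, at total rate $\lambda_Jt^{-1/2}$, and let $S'$ be the new value of $S$. The likelihood ratio of this change has second moment $e^{\lambda_J}$. By Cauchy--Schwarz, $\P(S'<0)\leq C\sqrt{t\eps}$. Rank the particles emitted by the added arrows above all others. Then $S'=S-G$, where $G$ counts those not yet reabsorbed at time $t$.

By \eqref{walk}, each of these particles escapes reabsorption with probability at least $\gamma/2$ once the torus is large. Thus $\E G\geq c\gamma\sqrt t$, while $\E G^2\leq Ct$. The Paley--Zygmund inequality gives
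\[
c\gamma^2\leq\P(G\geq k)\leq\P(S\geq k)+\P(S'<0)\leq\P(h_i\geq k)+C\sqrt{t\eps}.
\]
For small $c_2$ we conclude that $\P(h_i\geq k)\geq c\gamma^2$. Summing over the admissible labels gives $\E_{\pi_{n,N}}(m_0-k)_+\geq c\gamma^6/t$. The left side equals $N/n-\E_{\pi_{n,N}}[m_0\wedge k]$, so it converges to $\E(M_0-k)_+$. Take $t=Ck^2$ in the transient case and $t=Ck^2\log^2k$ if $d=2$.
\end{proof}

\section{Universal Stationary Distribution}
From now on we assume \eqref{hyp} with $d_0=10^5$, and we put $\beta=10^4$. All estimates are uniform in $\rho\leq\rho_c$. We will use the following form of the Clark--Ocone formula \cite[Theorem 1.5]{LP}.

\begin{lemma}[Poisson variance formula]\label{lem:CO}
Let $F$ be a square-integrable function of a Poisson process $\omega$ with intensity $ds\otimes\mu(da)$, where $s\in\mathbb{R}$ and $\mu$ is $\sigma$-finite. Let $\mathcal F_s$ be generated by the points before time $s$. Then
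\[
\Var F=\iint\E\Big[\E\big[F(\omega+\delta_{(s,a)})-F(\omega)\,\big|\,\mathcal F_s\big]^2\Big]\,\mu(da)\,ds.
\]
\end{lemma}

\subsection{Decorrelation}
\begin{lemma}\label{lem:conc}
Let $\phi_x=\phi(m_x,M_x)$ with $0\leq\phi\leq1$. For $t\geq1$,
\[
\E\Big|\sum_xp_t(x)\phi_x-\E\phi_0\Big|\leq Ct^{-2\beta}.
\]
\end{lemma}
\begin{proof}
By Lemma \ref{lem:unique}, the sum $F=\sum_xp_t(x)\phi_x$ at time $0$ is a function of the arrows. Add an arrow at time $-s$. For each of the two densities, the states with and without this arrow arise from a common configuration by placing extra particles on a single site, one of the ends of the arrow. The change in $F$ is therefore at most a sum of four terms. Each term is the $p_t$-weight of the set of sites occupied at time $0$ by one such family of extra particles.

Consider one family. Enlarge it to infinitely many particles $1,2,\dots$, ranked above all others, and let $Y_i(u)$ be the position of particle $i$ a time $u$ after insertion. Follow the arrows of type $\infty$ from the insertion point. Let $S$ be the sum of the types of the finite-type arrows that leave this path by time $0$. Particles with $i>S$ are still on the path, so the occupied sites are among $Y_1(s),\dots,Y_{S+1}(s)$. The variable $S$ is independent of the past, and is dominated by $J$ times a Poisson variable of mean $\Lambda s$. Hence, for $\ell_s=1+C_1s$ with $C_1$ large, we have $\E[S+1;\,S+1>\ell_s]\leq Ce^{-s}$.

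Split according to whether $S+1\leq\ell_s$, and express each squared conditional expectation through two conditionally independent continuations $Y,\widetilde Y$. Sum over all translates of the added arrow. By translation invariance and $p_t*p_t=p_{2t}\leq p_{2t}(0)$, the result is at most
\[
2\sum_{i,k\leq\ell_s}\E\,p_{2t}\big(Y_i(s)-\widetilde Y_k(s)\big)+Cp_{2t}(0)e^{-2s}.
\]
By stationarity, the law of the paths $Y,\widetilde Y$ does not depend on the insertion time. The difference $Y_i-\widetilde Y_k$ is a rate-one walk with steps $p$, run by a clock of speed at least one. Therefore
\[
\int_{s_0}^\infty\E\,p_{2t}\big(Y_i(s)-\widetilde Y_k(s)\big)\,ds\leq\int_{s_0}^\infty p_{2t+u}(0)\,du,\qquad s_0\geq0.
\]
The types and directions of the added arrow have total rate $\Lambda$. Lemma \ref{lem:CO} now gives
\[
\Var F\leq C\int_0^\infty\ell_u^2\,p_{2t+u}(0)\,du+Cp_{2t}(0)\leq Ct^{3-d_0/2}\leq Ct^{-4\beta}.\qedhere
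\]
\end{proof}

To bound correlations between nearby sites, we look back a time $t\geq1$. A \emph{source} is either a site $y$ at time $-t$, with mass $m_y(-t)$, or the endpoint of an arrow of type $j\leq J$ in $(-t,0]$, with mass $j$. A source \emph{feeds} $x$ if the path of arrows of type $\infty$ starting from it is at $x$ at time $0$. Trace each particle back to the last finite-type arrow that carried it. This shows that $m_x$ is at most the total mass of the sources feeding $x$. Let $n_x$ be the number of these sources, and let $S_x^\rho(\phi)$ be the sum of $\phi$ over their masses in the system of density $\rho$.

\begin{lemma}\label{lem:source}
We have $\P(n_x>t^3)\leq Ct^{-\beta}$. For at most three distinct sites $x_i$, densities $\rho_i\leq\rho_c$ and bounded functions $\phi_i\geq0$,
\[
\E\prod_iS^{\rho_i}_{x_i}(\phi_i)\leq\prod_i\Big(\E\phi_i(m_0^{\rho_i})+\Lambda t\max_{j\leq J}\phi_i(j)\Big)+Ct^{-\beta}\prod_i\sup\phi_i.
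\]
\end{lemma}
\begin{proof}
Let $N_s$ count the sites whose path from time $-s$ ends at $x$. As $s$ increases, $N_s$ jumps by $+1$ and by $-1$ at equal rates, each at most $N_s$. So $\E N_s=1$ and $\frac{d}{ds}\E N_s^k\leq C_k\E N_s^{k-1}$ for $k\geq2$, whence $\E N_s^k\leq C_kt^k$ for $s\leq t$. Given the arrows of type $\infty$, the variable $n_x-N_t$ is Poisson with mean $(\Lambda-1)\int_0^tN_s\,ds$. Thus $\E n_x^k\leq C_kt^{2k}$, and the first claim follows from Markov's inequality.

Distinct sites are fed by distinct sources. Paths move independently until they meet, and stay together afterwards. Hence the probability that given sources feed the respective $x_i$ is at most the product of the individual probabilities. The sources are independent of the arrows of type $\infty$ in $(-t,0]$, and those coming from arrows form a Poisson process. Given the past at time $-t$, the expected product is therefore at most
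\[
\prod_i\Big(\sum_yp_t(x_i-y)\phi_i(m^{\rho_i}_y(-t))+t\sum_{j\leq J}\lambda_j\phi_i(j)\Big).
\]
Use Lemma \ref{lem:conc} to replace the averages by their means, one at a time.
\end{proof}

\begin{corollary}\label{cor:three}
Let $K\geq1$ and $\psi(k)=1+k\wedge K$. For distinct sites $x,y,z$,
\[
\E\big[\psi(m_x)^2\psi(m_y)\psi(m_z)\big]\leq CK^{1/100}\,\E\psi(m_0)^2.
\]
\end{corollary}
\begin{proof}
Take $t=K^{1/600}$, so that $K^4t^{-\beta}\leq1$. We have $\psi(m_y)\leq1+S^\rho_y(\psi)$, and likewise at $z$. On $\{n_x\leq t^3\}$, Cauchy--Schwarz gives $\psi(m_x)^2\leq2t^3(1+S^\rho_x(\psi^2))$. Lemma \ref{lem:source} bounds the expectation by $Ct^5(\E\psi(m_0)^2+t)\leq Ct^6\E\psi(m_0)^2$.
\end{proof}

\subsection{Mean-Field Calculation}
The rate equations are replaced by an exact identity. Let $H=\int_0^tp_s\,ds$. Then
\begin{equation}\label{H}
H-p*H=\delta_0-p_t,\qquad\sum_yH(y)=t,\qquad 0\leq H(y)\leq H(0)\leq C.
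\end{equation}
For $\zeta_1,\zeta_2\in(0,1]$ put $f(k,l)=1-\zeta_1^k\zeta_2^l$ and $f_x=f(m_x,D_x)$. For an arrow of type $j$ leaving the origin, let $a_j$ be the value of $f$ on its load and $r_j$ the value of $f$ on what remains. Thus $a_\infty=f_0$ and $r_\infty=0$.

\begin{lemma}\label{lem:identity}
For every $t>0$,
\begin{multline}\label{identity}
\sum_j\lambda_j\,\E\Big[a_j\Big(\sum_{y\neq0}p_t(y)f_y-(1-p_t(0))r_j\Big)\Big]\\
=\sum_j\lambda_j\sum_zp(z)\sum_{y\neq0,z}\E\big[a_jf_y\big(H(y-z)f_z-H(y)r_j\big)\big].
\end{multline}
\end{lemma}
\begin{proof}
Consider the formal sum $\sum_x\Phi_x$, where $\Phi_x=H(0)f_x-\frac12\sum_{y\neq x}H(y-x)f_xf_y$. Write $a=a_j$ and $r=r_j$. An arrow of type $j$ from $0$ to $z$ replaces $f_0=a+r-ar$ by $r$, and $f_z$ by $f_z+a-af_z$. Both $f_0+f_z$ and $f_0f_z$ change by $a(r-f_z)$. The formal sum therefore changes by
\[
a\sum_y\big(H(y)-H(y-z)\big)\tilde f_y+a\sum_{y\neq0,z}f_y\big(H(y-z)f_z-H(y)r\big),
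\]
where $\tilde f_0=r$ and $\tilde f_y=f_y$ otherwise. Sum this against the rates $\lambda_jp(z)$ and take expectations. All sums converge absolutely, so by translation invariance the result is the time derivative of $\E\Phi_0$, which is zero. Now use \eqref{H}.
\end{proof}

The left side of \eqref{identity} involves distant sites and nearly factorises. The short-range correlations are confined to the right side, which is cubic in $f$. Define
\[
A_\rho(\theta)=\rho-\E g_\theta(m_0)\geq0,\qquad B_\rho(\theta)=\frac{A_\rho(\theta)^2+\delta A_\rho(\theta)}{\theta}.
\]
The function $A_\rho$ is non-decreasing. For $k\geq2$ we have $k-g_\theta(k)\geq c\min(\theta k^2,k)$. Hence, with $K=2/\theta$ and $\psi(k)=1+k\wedge K$,
\begin{equation}\label{Atail}
\theta\,\E\psi(m_0)^2+\E[m_0;\,m_0>K]\leq C\big(A_\rho(\theta)+\theta\big).
\end{equation}

\begin{lemma}\label{lem:B}
There is a continuous function $b:[0,\rho_c]\to[0,\infty)$ such that $|B_\rho(\theta)-b(\rho)|\leq C\theta^{1/3}$.
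\end{lemma}
\begin{proof}
Fix $\theta_0\leq1/2$, and put $K=2/\theta_0$ and $t=K^{1/100}$. For $\theta\in[\theta_0/2,\theta_0]$, apply \eqref{identity} with $\zeta_1=1-\theta$ and $\zeta_2=1$, so that $f_x=\theta g(m_x)$. Denote the right side by $\theta^3T(\theta)$.

Write $G=\E g(m_0)=\rho-A_\rho(\theta)$ and $G_j=\E g(m_0\wedge j)$. For $j\leq J$,
\[
a_jr_j=\theta^2g(j)(1-\theta)^{-j}\big(g(m_0)-g(m_0\wedge j)\big).
\]
By Lemma \ref{lem:conc}, the left side of \eqref{identity} divided by $\theta^2$ is
\[
G^2+\sum_{j\leq J}\lambda_j\Big(GG_j-\frac{g(j)}{(1-\theta)^j}(G-G_j)\Big)+O(K^2t^{-\beta}).
\]
Expand $G_j$ and $g(j)(1-\theta)^{-j}$ to first order in $\theta$. The expression becomes $Q_\rho(G)+\theta(e_1+e_2G)+O(\theta^2)$, where $e_1,e_2$ are bounded and do not depend on $\theta$. By \eqref{delta},
\[
B_\rho(\theta)=T(\theta)-e_1-e_2\rho+O\big(A_\rho(\theta)+\theta\big).
\]

The quantity $T(\theta)$ is a linear combination of expectations, with coefficients that do not depend on $\theta$ and have total absolute value at most $Ct$. Each expectation is that of a product of single-site functions at two or three distinct sites. Each such function is at most $C\psi$, and varies by at most $C\theta_0\psi^2$ as $\theta$ ranges over $[\theta_0/2,\theta_0]$. This is because $0\leq g_\theta(k)-g_{\theta_0}(k)\leq\min(\theta_0k^2,K)$. Corollary \ref{cor:three} and \eqref{Atail} give
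\[
|B_\rho(\theta)-B_\rho(\theta_0)|\leq C\theta_0^{-1/50}\big(A_\rho(\theta_0)+\theta_0\big)\leq C\theta_0^{1/3}\big(1+B_\rho(\theta_0)\big),
\]
where the last step uses $A_\rho(\theta_0)^2\leq\theta_0B_\rho(\theta_0)$.

Iterating this from $\theta_0=1/2$ shows first that $B_\rho$ is uniformly bounded, and then that it converges at the stated rate. The limit is continuous because each $B_\rho(\theta)$ is continuous in $\rho$.
\end{proof}

\begin{corollary}\label{cor:tails}
We have $A_\rho(\theta)\leq C\sqrt\theta$. For $K\geq10$ and $y\neq0$,
\begin{equation}\label{UI}
\E[M_0;\,M_0>K]+\E[M_0M_y;\,M_0\vee M_y>K]\leq CK^{-1/3}.
\end{equation}
If $\rho<\rho_c$, then also
\begin{equation}\label{sub}
\E\binom{m_0}{2}=\frac{b(\rho)}{\delta},\qquad\E[m_0;\,m_0>K]\leq C\eps^{-3}K^{-4/3}.
\end{equation}
\end{corollary}
\begin{proof}
The first claim holds because $B_\rho$ is bounded. Together with \eqref{Atail}, it controls the first term of \eqref{UI}. By Corollary \ref{cor:three} and \eqref{Atail}, the event $\{K'/2<M_0\vee M_y\leq K'\}$ contributes at most $C(K')^{-1+1/100+1/2}$ to the second term. Sum over $K'=2K,4K,\dots$.

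If $\rho<\rho_c$ then $A_\rho(\theta)\leq C\theta/\eps$, so Lemma \ref{lem:B} gives $|A_\rho(\theta)/\theta-b(\rho)/\delta|\leq C\theta^{1/3}\eps^{-3}$. As $\theta\downarrow0$, the quantity $(k-g_\theta(k))/\theta$ increases to $\binom k2$. This gives the first part of \eqref{sub}. For $k\geq5/\theta$ the same quantity falls short of $\binom k2$ by at least $k/\theta$. Taking $\theta=5/K$ gives the second part.
\end{proof}

\subsection{Positivity of the Amplitude}
It remains to show that $b(\rho_c)>0$. Let $\eps=\rho_c-\rho$ be small and positive, and fix
\begin{equation}\label{param}
t=\eps^{-1/200},\qquad\theta=\eps^4,\qquad K=\eps^{-18}.
\end{equation}
Then $K^{-1/3}=\eps^6$ and $K^2t^{-\beta}\leq\eps^6$. For any $\phi_x=\phi(m_x,M_x)$ with $0\leq\phi_x\leq CM_x$, we have
\begin{equation}\label{factor}
\E\Big[M_0\Big|\sum_{y\neq0}p_t(y)\phi_y-\E\phi_0\Big|\Big]\leq C\eps^6.
\end{equation}
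Indeed, by \eqref{UI} we may replace $M_0$ by $M_0\ind\{M_0\leq K\}$ and $\phi_y$ by $\phi_y\ind\{M_y\leq K\}$, after which Lemma \ref{lem:conc} applies.

We need two estimates on the particles of $D$. The first says that they tend to sit on large clusters of $m$.

\begin{lemma}\label{lem:large}
For small $\eps$, we have $\E[D_0;\,m_0\geq c/\eps]\geq\eps/2$.
\end{lemma}
\begin{proof}
Let $Z_x=\sum_yH(y-x)m_y$ and $U=\sum_{y\neq0}p_t(y)(2m_y+v(m_y))$. Consider a particle of $D$ currently at the origin, and follow the value of $Z$ at its position. By \eqref{walk} and \eqref{H}, the drift of this value equals $U-w+wp_t(0)$ if $m_0\geq J$, and is at most $\Lambda U$ in any case.

Since $\E[2m_0+v(m_0)]=w-\delta\leq w$, estimate \eqref{factor} gives $\E[D_0(U-w)_+]\leq C\eps^6$. Also $\E[D_0;\,m_0<J]\leq\E[\tau D_0]\leq C\eps^2$. Hence the positive part of the drift, summed over the particles of $D$ at the origin, has mean at most $C\eps^2$.

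Let $s>0$. The mean of $D_0e^{-sZ_0}$ is constant in time. By translation invariance, the drift of $e^{-sZ}$ along a particle, summed over the particles of $D$ at the origin, therefore has mean zero. The sums involved are absolutely integrable by Corollary \ref{cor:pair} with $\rho'=0$.

We use $e^{-x}-1\geq-x$ for all jumps, with one improvement. If $m_0\geq J$, an arrow of type $J$ from $0$ to $z$ lowers $Z_0$ by $J(H(0)-H(z))\geq0$. Averaged over $z$, this decrease is $J(1-p_t(0))\geq1/2$. For these jumps we use $e^{x}-1\geq x+x^2/2$, valid for $x\geq0$. We obtain
\[
cs^2\,\E[D_0e^{-sZ_0};\,m_0\geq J]\leq Cs\eps^2.
\]
Take $s=C_2\eps$ with $C_2$ large. Then $\E[D_0;\,Z_0\leq1/s]\leq\eps/4$ for small $\eps$.

Finally, let $W=Z_0-H(0)m_0$. Corollary \ref{cor:pair} gives $\E[D_0W]\leq Ct\eps$, so $\E[D_0;\,W>1/(2s)]\leq Ct\eps^2\leq\eps/4$. Outside the two events just considered, $H(0)m_0\geq1/(2s)$.
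\end{proof}

The second estimate limits the mass nearby at the moments when a particle of $D$ is chipped off.

\begin{lemma}\label{lem:chip}
For small $\eps$ and all $y\neq0$, we have $\E[\tau D_0m_y]\leq C\eps^{1.04}$.
\end{lemma}
\begin{proof}
Let $\ell=\eps^{-0.9}$, and let $m'$ be the system of density $\rho_c-\eps^{0.04}$. Then
\[
m_y\leq\ell+(M_y-m'_y)+(m'_y-\ell)_+.
\]
By Corollary \ref{cor:pair} and $\tau\leq J$, the first two terms contribute at most $C\eps^{1.1}$ and $C\eps^{1.04}$. By \eqref{UI}, the third contributes at most $C\eps^6+J\,\E[(M_0\wedge K)(m'_y\wedge K-\ell)_+]$.

Let $\phi(k)=(k\wedge K)\ind\{k>\ell/t^3\}$, which vanishes for $k\leq J$. On $\{n_y\leq t^3\}$, the quantity $(m'_y\wedge K-\ell)_+$ is at most the sum of $\phi$ over the sources feeding $y$. Also $M_0\wedge K\leq S_0^{\rho_c}(\,\cdot\wedge K)$. Lemma \ref{lem:source} and \eqref{sub} bound the last expectation by
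\[
Ct\,\eps^{-0.12}(\ell/t^3)^{-4/3}+C\eps^6\leq C\eps^{1.055}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:pos}
We have $b(\rho_c)>0$.
\end{lemma}
\begin{proof}
Put $X=\E g(D_0)$ and $X_1=\E[m_0g(D_0)]$. The function $k-g(k)$ is non-negative and non-decreasing, so
\begin{equation}\label{X}
0\leq\eps-X=\E[D_0-g(D_0)]\leq A_{\rho_c}(\theta)\leq C\eps^2.
\end{equation}
With Lemma \ref{lem:large}, this gives $X\geq\eps/2$ and $X_1\geq c$ for small $\eps$.

In \eqref{identity} take $\zeta_2=1-\theta$, and apply the operator $\mathcal D=\theta^{-1}-\partial/\partial\zeta_1$ at $\zeta_1=1$. We may differentiate under the expectations because $\E m_0<\infty$. Write a prime for $-\partial/\partial\zeta_1$. At $\zeta_1=1$,
\[
f_x=\theta g(D_x),\qquad f_x'=m_x(1-\theta)^{D_x}\geq0,\qquad\E f_x=\theta X,\qquad\E f_x'=\rho-\theta X_1.
\]
For $j\leq J$ we have $a_j=\theta g(\tau_j)$, $a_j'=(m_0\wedge j)(1-\theta)^{\tau_j}$ and $r_j=\theta g(D_0-\tau_j)$. Moreover $a_jr_j'=0$, because a load containing a particle of $D$ leaves no particle of $m$ behind. Hence $\mathcal D(a_jr_j)=(g(\tau_j)+a_j')r_j$.

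If $r_j>0$, the load is full, so $m_0\wedge j+\tau_j=j$. We also have $g(\tau_j)\geq\tau_j(1-\theta)^{\tau_j}$ and $(1-\theta)^{\tau_j}g(D_0-\tau_j)=g(D_0)-g(\tau_j)$. Therefore
\begin{equation}\label{Dar}
\theta j\big(g(D_0)-\tau_j\big)\leq\mathcal D(a_jr_j)\leq\theta JD_0.
\end{equation}

Consider first the left side of \eqref{identity}. We have $\mathcal D(a_jf_y)=a_j'f_y+a_j(f_y'+f_y/\theta)$. Each of these two terms is $\theta$ times a product of single-site functions bounded by $M_0$ and $M_y$. So \eqref{factor} lets us factorise the expectations, with error $O(\theta\eps^6)$. After applying $\mathcal D$ and dividing by $\theta$, the left side is at most
\begin{align*}
&X^2+2X(\rho-\theta X_1)+\sum_{j\leq J}\lambda_j\Big(X\,\E[m_0\wedge j]+(\rho+X)\E\tau_j-j(X-\E\tau_j)\Big)+C\eps^6\\
&\qquad=(X-\eps)^2-2\theta XX_1+C\eps^6.
\end{align*}
The equality uses both relations in \eqref{tau}.

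On the right side of \eqref{identity}, the terms $\mathcal D(a_jf_yf_z)$ are non-negative and may be dropped. By \eqref{Dar}, the others satisfy
\[
\mathcal D(a_jr_jf_y)=\mathcal D(a_jr_j)f_y+a_jr_jf_y'\leq\theta^2\big(JD_0D_y+\tau D_0m_y\big).
\]
By Corollary \ref{cor:pair} and Lemma \ref{lem:chip}, the right side, after the same operations, is at least $-C\theta t\eps^{1.04}$.

Combining the two sides with \eqref{param} and \eqref{X}, we find
\[
B_{\rho_c}(\theta)\geq\frac{(X-\eps)^2}{\theta}\geq2XX_1-C\eps^{1.03}\geq c\eps-C\eps^{1.03}.
\]
Lemma \ref{lem:B} now gives $b(\rho_c)\geq c\eps-C\eps^{1.03}-C\eps^{4/3}$. This is positive for small $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Set $b=b(\rho_c)>0$. The claims about the second moment follow from \eqref{sub}, \eqref{delta} and the continuity of $b(\rho)$.

For the tail, we may assume that $k\to\infty$ and $\eps^2k\to x\in[0,\infty)$. Fix $s>0$, and now let $1-\theta=e^{-s/k}$. Then $\sqrt k\,\delta\to2\sqrt x$, and Lemma \ref{lem:B} gives $k(A_\rho(\theta)^2+\delta A_\rho(\theta))\to bs$. Hence $\sqrt kA_\rho(\theta)\to\sqrt{x+bs}-\sqrt x$. Written out, this says that
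\[
\sqrt k\sum_{i\geq0}\big(1-e^{-si/k}\big)\nu_\rho(m_0>i)\longrightarrow\int_0^\infty\big(1-e^{-su}\big)\sqrt{\frac b{4\pi}}\,u^{-3/2}e^{-xu/b}\,du.
\]
Subtract this relation at $s$ from the same relation at $s+1$, and apply the continuity theorem for Laplace transforms. It follows that the measures $\sqrt k\sum_i\nu_\rho(m_0>i)\delta_{i/k}$ converge vaguely on $(0,\infty)$ to the measure with density $\sqrt{b/(4\pi)}\,u^{-3/2}e^{-xu/b}$. This density is continuous and $\nu_\rho(m_0>i)$ is monotone in $i$. Therefore $k^{3/2}\nu_\rho(m_0>k)$ converges to the value of the density at $u=1$, which is the assertion.
\end{proof}

\end{document}
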